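\documentclass[11pt]{article}
\title{\textbf{On static black hole solutions to the Einstein field equations with prescribed conformal infinity}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\usepackage{latexsym}
\usepackage{amsmath}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}
\newenvironment{pf}{{\noindent \it Proof.}}{{\hfill$\Box$}\\}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Vol}{\mathrm{Vol}}
\newcommand{\Area}{\mathrm{Area}}
\begin{document}
\maketitle
\let\thefootnote\relax\footnotetext{AMS Mathematics Subject Classification Numbers: Primary 53C25; Secondary 83C57, 58J32.}

\begin{abstract}
We prove a priori estimates for four-dimensional static vacuum black holes with negative cosmological constant and conformal infinity of positive genus. It follows that every smooth metric on a closed orientable surface of positive genus is the conformal infinity of a static black hole with any prescribed positive surface gravity. No smallness, symmetry or curvature condition is imposed on the metric.
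\end{abstract}

\section{Introduction}

This paper applies the method of B.-L. Chen \cite{Chen1} \cite{Chen2} to an existence problem. Chen attaches a Riemannian metric to a stationary spacetime, finds a Bochner formula with a good sign, and combines it with point picking and the strong maximum principle. The outcome is a local curvature estimate which needs no lower bound on the volume. He uses it to show that certain complete solutions are flat. When the cosmological constant is negative there are many non-flat solutions, and we will use estimates of this kind to construct them for large data.

A static metric $-u^2dt^2+g$ on $\R\times N^3$ solves the vacuum equation with cosmological constant $-3$ if and only if
\begin{equation}\label{static}
\nabla^2u=u(Ric+3g),\qquad \triangle u=3u .
\end{equation}
Let $\Sigma$ be a closed connected orientable surface and $N=[0,1)\times\Sigma$. We call a solution $(g,u)$ on $N$ a \emph{static black hole} with surface gravity $\kappa>0$ and conformal infinity $\gamma$ if

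i) $u=0$ and $|\nabla u|=\kappa$ on the horizon $H=\{0\}\times\Sigma$, and $u>0$ elsewhere;

ii) $u^{-1}$ is a smooth defining function for $\Sigma_\infty=\{1\}\times\Sigma$, and $u^{-2}g$ extends to a smooth metric up to $\Sigma_\infty$ which induces $\gamma$ there.

\noindent The conformal boundary of the spacetime is then $-dt^2+\gamma$. Every globally static conformal structure on $\R\times\Sigma$ has this form. If $\gamma$ has constant curvature $k$, examples are given by the Kottler metrics
\begin{equation}\label{kottler}
u^2=r^2+k-\frac{2m}{r},\qquad g=u^{-2}dr^2+r^2\gamma .
\end{equation}
The Dirichlet problem at infinity asks which pairs $(\gamma,\kappa)$ occur.

Anderson, Chru\'sciel and Delay \cite{ACD1} treated the horizon-free problem on $\R\times S^2$ for boundary metrics of nonnegative scalar curvature. They also constructed black holes of every genus, but only for a restricted class of boundary data; see also the perturbation results in \cite{ACD2}. To our knowledge, the problem for general $(\gamma,\kappa)$ has remained open.

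Multiplying $u$ by a constant, we may assume $\kappa=1$. The Riemannian metric associated to the black hole is
\begin{equation}\label{hat}
\hat g=u^2d\tau^2+g,\qquad \tau\in\R/2\pi\mathbb Z .
\end{equation}
It lives on $X=D\times\Sigma$, where $D$ is the open unit disc with polar angle $\tau$. By a \emph{filling} of $\gamma$ we mean an $O(2)$-invariant metric $\hat g$ on $X$ with $Ric(\hat g)=-3\hat g$ which is smoothly conformally compact on $\bar X=\bar D\times\Sigma$, with conformal infinity $[d\tau^2+\gamma]$. Invariance under reflections forces the form (\ref{hat}), and smoothness along $H$ forces $\kappa=1$. So a filling gives a static black hole. Two fillings are \emph{equivalent} if they differ by an equivariant diffeomorphism of $\bar X$ which is the identity on $\partial X$. Fillings \emph{converge} if their compactifications by a fixed defining function converge in $C^\infty(\bar X)$.

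Our first result is the following a priori estimate.

\begin{thm}\label{T1}
Let $\Sigma$ have genus at least one, and let $\mathcal K$ be a set of metrics on $\Sigma$ which is compact in the $C^\infty$ topology. There is a constant $C$ such that
\begin{equation}
\sup_X|Rm(\hat g)|\le C
\end{equation}
for every filling $\hat g$ of every $\gamma\in\mathcal K$. Moreover, every sequence of such fillings has a subsequence which converges, up to equivalence, to a filling.
\end{thm}

From it we obtain the solution of the Dirichlet problem.

\begin{thm}\label{T2}
Let $\Sigma$ have genus at least one. For every smooth metric $\gamma$ on $\Sigma$ and every $\kappa>0$, there is a static black hole on $[0,1)\times\Sigma$ with conformal infinity $\gamma$ and surface gravity $\kappa$. Equivalently, every $O(2)$-invariant conformal class on $S^1\times\Sigma$ bounds a Poincar\'e--Einstein metric of the form (\ref{hat}) on $D\times\Sigma$.
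\end{thm}

Physically, $\kappa/2\pi$ is the temperature, so an equilibrium black hole exists at every temperature. The role of the genus can be seen in (\ref{kottler}): for $k=1$ these black holes exist only when $\kappa\ge\sqrt3$. In our proof the genus enters through the Gauss--Bonnet formula on the horizon. We make no claim of uniqueness for general $\gamma$.

\begin{rem}
The degree theory of Anderson \cite{An}, and the recent compactness and existence theorems of Chang--Ge \cite{CG}, Loren \cite{Lo} and Mazurowski--Wang--Yao--Zhou \cite{MWYZ}, concern conformal infinities of positive or nonnegative Yamabe type. Here the Yamabe constant is negative unless $\gamma$ is flat, and one has to exclude collapsing and cusps. Li and Liu \cite{LL} construct large families of negative Yamabe type, within a special class of metrics for which the equations reduce to a single one.
\end{rem}

Besides Chen's method, we borrow the following ideas. The optical metric is used as in \cite{GSW}, and the rescaled Weyl tensor comes from \cite{Fr}. Lemma \ref{volume} is a localized form of the volume comparison of Dutta--Javaheri \cite{DJ} and Li--Qing--Shi \cite{LQS}. It plays the role of the Liouville theorems of \cite{CG} \cite{Lo} \cite{MWYZ}. The first half of Lemma \ref{censor} is a form of topological censorship \cite{GSWW}. Counting solutions by a degree goes back, for Einstein fillings, to \cite{An}. We do the counting by means of analyticity, as in Dancer's bifurcation theory \cite{BT}.

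Section 2 contains the Bochner formulas and their first consequences. Theorem \ref{T1} is proved in Section 3, and Theorem \ref{T2} in Section 4.

\section{Static black holes}
\subsection{Preliminaries}

Let $\hat g$ be a filling. Its distance, balls and Laplacian carry a hat, and $d_H$ is the distance to $H$. We identify invariant functions on $X$ with functions on $N$, and put
$$f=\log u,\qquad W=|\nabla u|^2,\qquad e=|\nabla f|^2 .$$
The Gauss curvatures of $\gamma$ and $H$ are $K$ and $K_H$. By (\ref{static}), $g$ has scalar curvature $-6$, and as a distribution
\begin{equation}\label{lapf}
\hat\triangle f=3+2\pi\delta_H .
\end{equation}
The horizon is totally geodesic. In normal coordinates $g=dr^2+g_r$, where $g_r$ is even and $u$ is odd in $r$. The Gauss equation and (\ref{static}) give
\begin{equation}\label{hor}
u=r-\tfrac16K_Hr^3+O(r^5).
\end{equation}

Theorem 1.3 of \cite{Chen1} concerns a 4-d spacetime with a timelike Killing field and Einstein constant $\lambda$. It says that if a ball of radius $a$ for the associated Riemannian metric has compact closure, then the curvature on the ball of half the radius is at most $C(a^{-2}+\max\{-\lambda,0\})$, with $C$ universal. Applied outside $H$, it gives
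\begin{equation}\label{chen}
|Rm(\hat g)|\le C(1+d_H^{-2}).
\end{equation}

As in \cite{Chen2}, we take limits of Einstein metrics with bounded curvature after pulling them back by the exponential map to a tangent ball of fixed radius. A subsequence converges smoothly to a real analytic Einstein metric, which we call a \emph{local limit}.

\subsection{Field equations in the optical metric}

Let $Z=u^{-1}$ and $\bar g=Z^2g$. The metric $\bar g$ is smooth up to $\Sigma_\infty$, and $H$ is at infinite $\bar g$-distance. We write $d$ for the $\bar g$-distance to $\Sigma_\infty$. In this subsection all operations refer to $\bar g$. Note that $|\nabla Z|^2=e$. The equations (\ref{static}) become
\begin{equation}\label{opt}
\nabla^2Z=-\tfrac12Z\,\bar Ric,\qquad Z^2\bar R=6(1-|\nabla Z|^2).
\end{equation}
Thus $\Sigma_\infty$ is totally geodesic with unit normal $\nu=\nabla Z$. Let $E$ be the trace-free part of $\bar Ric$. Differentiate the second equation in (\ref{opt}). Then differentiate the first one, commute the derivatives, and express the curvature tensor through $\bar Ric$. The results are
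$$Z\,\nabla\bar R=6E(\nabla Z),\qquad Z(\nabla_iE_{jk}-\nabla_jE_{ik})=Z_iE_{jk}-Z_jE_{ik}.$$
At $Z=0$ they imply $E=0$. So $S=E/Z$ is smooth up to $\Sigma_\infty$, and
\begin{equation}\label{S}
\bar Ric=ZS+\tfrac13\bar R\bar g,\quad \nabla\bar R=6S(\nabla Z),\quad \mathrm{tr}\,S=0,\quad \nabla_iS_{jk}=\nabla_jS_{ik}.
\end{equation}
In particular $\nabla^*\nabla S=\bar Rm\ast S$. On $\Sigma_\infty$ the Gauss equation gives $\bar R=6K$. Hence, for $A,B$ tangential,
\begin{equation}\label{bc}
S_{\nu A}=\nabla_AK,\qquad \nabla_\nu S_{AB}=\nabla^\gamma_A\nabla^\gamma_BK,\qquad \nabla_\nu S_{\nu\nu}=-\triangle_\gamma K .
\end{equation}
The trace-free Ricci tensor of $g$ is $\frac12E$, so
\begin{equation}\label{Sric}
|Ric(g)+2g|_g=\tfrac12Z^3|S|.
\end{equation}
The rescaling $(\bar g,Z,\gamma)\mapsto(\lambda^2\bar g,\lambda Z,\lambda^2\gamma)$ preserves these equations and multiplies $|S|$ by $\lambda^{-3}$.

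\subsection{Bochner formulas}

The Hessian of $f$ in the unit direction of $\partial_\tau$ equals $e$. So by (\ref{lapf}) we have, away from $H$, Chen's formula
\begin{equation}\label{B1}
\hat\triangle e=2|\nabla^2f|^2+2e(e-3).
\end{equation}
We need a version which is regular at the horizon. The Bochner formula for $u$ and (\ref{static}) give
\begin{equation}\label{B2}
\triangle W-\langle\nabla f,\nabla W\rangle=2|\nabla^2u|^2,\qquad \triangle u^2-\langle\nabla f,\nabla u^2\rangle=6u^2 .
\end{equation}
Put
$$y=\frac{W-1}{u^2}=e-Z^2 .$$
By (\ref{hor}), $y$ is smooth and even in $r$ near $H$, and $y=-K_H$ on $H$. At infinity $y\to1$. The operator $\triangle_6=\triangle+3\langle\nabla f,\nabla\,\cdot\,\rangle$ is the Laplacian of the six-dimensional metric $g+u^2g_{S^3}$, which is smooth across $H$. Hence the maximum principle for $\triangle_6$ applies at points of $H$ as well. From (\ref{B2}),
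\begin{equation}\label{B3}
\triangle_6y+6y=2|Ric+3g|^2 .
\end{equation}
The tensor $Ric+3g$ has trace $3$. Where $W>0$, let $a$ be its value on the unit vector along $\nabla u$. Then
\begin{equation}\label{B4}
\triangle_6y+6y\ge2a^2+(3-a)^2,\qquad a=y+\frac{u\langle\nabla u,\nabla y\rangle}{2W}.
\end{equation}
Equality holds exactly when $W$ is locally a function of $u$ and the level sets of $u$ are umbilic.

\begin{lem}\label{grad}
Every filling has the following properties, with universal constants.

i) $y\le3$. Thus $K_H\ge-3$, $W\le1+3u^2$ and $e\le3+Z^2$.

ii) $e\le3+C(d_H^{-1}+d_H^{-2})$.

iii) For $x\notin H$ there is $x'$ with $\hat d(x,x')=3$ and $f(x')\ge f(x)+1$.

iv) $d\le CZ$ wherever $Z\le C^{-1}$.
\end{lem}
\begin{pf}
i) At a maximum with $y>3$ we have $W>0$ and $a=y$. Then (\ref{B4}) gives $0\ge3(y-1)(y-3)$, which is false.

ii) By (\ref{B1}), $v=e-3$ satisfies $\hat\triangle v\ge2v^2$ where it is positive. Let $b<d_H(x)$ and $r=\hat d(x,\cdot)$. At a positive maximum of $(b^2-r^2)^2v$ on $\hat B(x,b)$, use $\hat\triangle r\le3\coth r\le3+3/r$ in the barrier sense. This gives $v(x)\le C(b^{-1}+b^{-2})$.

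iii) We have $\hat\triangle\log\cosh r\le4$ in the barrier sense. So $f-\frac12\log\cosh r$ is strictly subharmonic off $H$, and it is $-\infty$ on $H$. Its maximum over the closed ball of radius $3$ is therefore attained on the boundary, and $\frac12\log\cosh3>1$.

iv) By i), if $u(x)$ is large then $u\ge C^{-1}u(x)$ on $\hat B(x,3)$. So the step in iii) has $\bar g$-length at most $CZ(x)$. Iterate and sum the geometric series.
\end{pf}

The next lemma is the starting point of the continuity method. We claim no novelty for it. The comparison with a model solution follows \cite{BS} \cite{CS}, and for $k=-1$ see also \cite{LN}.

\begin{lem}\label{unique}
If $K\equiv k$ with $k\in\{-1,0\}$, then every filling of $\gamma$ is equivalent to the Kottler metric with surface gravity one.
\end{lem}
\begin{pf}
By (\ref{opt}), $W-u^2=-\bar R/6$ tends to $-K\le1$ at infinity, and it equals $1$ on $H$. By (\ref{B2}) it satisfies the maximum principle, since $|\nabla^2u|^2\ge3u^2$. So $y\le1$.

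Suppose $k=-1$. Integrating
$$\mathrm{div}\big((1+u^2)^{-3/2}\nabla u\big)=3u^3(1+u^2)^{-5/2}(1-y)$$
gives $\Area(H)\le\Area(\gamma)=-2\pi\chi(\Sigma)$, with equality only if $y\equiv1$. The reverse inequality follows from $K_H\ge-1$. Hence $y\equiv1$.

Suppose $k=0$. For $l\in[-1,0]$ consider the Kottler metric with boundary curvature $l$ and surface gravity one. Its horizon is at $r_l=(1+\sqrt{1-3l})/3$, and $2m=r_l^3+lr_l\ge0$. Its function $y$ has the form $Y_l(u^2)$, with $Y_l$ smooth in both variables, $1+u^2Y_l>0$, $Y_{-1}\equiv1$ and $Y_0(0)=0$. On our filling put $v_l=y-Y_l(u^2)$. We have
$$\triangle_6Y_l(u^2)=(6u^2+8W)Y_l'+4u^2WY_l'',\qquad W=1+u^2y,$$
and the Kottler metric satisfies (\ref{B4}) with equality. Subtracting, we find $\triangle_6v_l+\langle b,\nabla v_l\rangle+cv_l\ge0$ near any zero of $v_l$, with $b$ and $c$ bounded. So $v_l\le0$ implies $v_l<0$ or $v_l\equiv0$. At infinity $u^2v_l\to l$, uniformly in $l$. Therefore the set of $l\in[-1,0)$ with $v_l\le0$ is open and closed, and it contains $-1$. It follows that $v_0\le0$, so $K_H\ge0$. Since $H$ is a torus, $K_H\equiv0$, and then $v_0\equiv0$.

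In both cases $W>0$ is the same function of $u$ as in the model, and (\ref{B4}) is an equality. So $g$ is a warped product over the variable $u$. The equation $\triangle u=3u$ and the boundary value $\gamma$ determine the warping function.
\end{pf}

\section{A priori estimates}

In this section $\Sigma$ has genus at least one and $\gamma\in\mathcal K$. Unless stated otherwise, positive constants $c,C$ depend only on $\mathcal K$.

\subsection{Estimates near conformal infinity}

\begin{lem}\label{reg}
Rescale the optical data of a filling by any $\lambda\ge1$, and suppose that then $|S|\le A$. The normal exponential map of $\Sigma_\infty$ is a diffeomorphism onto a collar $\{d\le c\}$, on which $Z=d+O(d^3)$. On each set $\{d\le b\}$, all covariant derivatives of $S$, $\bar Rm$ and $Z$ are bounded. The constants depend only on $\mathcal K$, $A$, $b$ and the order of the derivative.
\end{lem}
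\begin{pf}
The inequality $|\nabla Z|^2\le3+Z^2$ survives the rescaling, so $Z$ and $\nabla Z$ are bounded on $\{d\le b\}$. By (\ref{S}) and the boundary value $\bar R=6K$, so is the curvature. Along a geodesic normal to $\Sigma_\infty$, (\ref{opt}) gives $Z=s+O(s^3)$. So within a uniform length such a geodesic neither returns to $\Sigma_\infty$ nor has a focal point. This gives the collar.

Double the manifold across $\Sigma_\infty$. The doubled metric is $C^{2,1}$, its curvature is bounded on $\{d\le b\}$, and the collar gives a lower volume bound. By \cite{CGT} \cite{JK} there are harmonic charts of uniform size with uniform $W^{2,p}$ bounds, $p>3$. At a boundary point we replace the two tangential coordinates by their even parts and the normal coordinate $x^3$ by its odd part. This gives a harmonic chart of uniform size in which
$$\bar g_{A3}=0,\qquad \partial_3\bar g_{AB}=\partial_3\bar g_{33}=0\qquad\text{on }x^3=0 .$$
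On the half ball, each component of $\bar g$ thus solves a Dirichlet or Neumann problem for the equation $\bar g^{ab}\partial_a\partial_b\bar g_{ij}=-2\bar R_{ij}+Q(\bar g,\partial\bar g)$. By (\ref{bc}), each component of $S$ solves a Dirichlet or Neumann problem for $\nabla^*\nabla S=\bar Rm\ast S$. These problems are coupled only through lower order terms, and their data are controlled by $K$. The $L^p$ estimates and interpolation bound $S$ in $W^{2,p}$ on a smaller half ball. If $\bar g$ and $S$ are bounded in $W^{j,p}$, $j\ge2$, then by (\ref{opt}) and (\ref{S}) so are $Z$, $\bar R$ and $\bar Ric$. The two boundary problems then bound first $\bar g$ and then $S$ in $W^{j+1,p}$. Interior charts are treated in the same way.
\end{pf}

For any metric $\hat\gamma$ in the conformal infinity there is a unique defining function $\rho$ such that, in a collar,
\begin{equation}\label{FG}
\hat g=\rho^{-2}(d\rho^2+G_\rho),\qquad G_\rho=\hat\gamma-\rho^2P_{\hat\gamma}+O(\rho^3),
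\end{equation}
where $P_{\hat\gamma}$ is the Schouten tensor (see \cite{GL} \cite{An}). In particular
\begin{equation}\label{FG2}
\hat\triangle(-\log\rho)=3+\tfrac14R_{\hat\gamma}\rho^2+O(\rho^3).
\end{equation}

\begin{lem}\label{volume}
For $x\in X$ and $p\in\partial X$, the limit $w_x(p)=\lim_{z\to p}(\hat d(x,z)+\log Z(z))$ exists. For every $\eta>0$ there is $C(\eta)$ with the following property. If $\min w_x\le-C(\eta)$, then $\Vol\hat B(x,1)$ is at least $1-\eta$ times the volume of the unit ball in hyperbolic space.
\end{lem}
\begin{pf}
Let $r=\hat d(x,\cdot)$ and $\hat\gamma=d\tau^2+\gamma$, so that $\rho/Z\to1$.

\emph{Step 1: $w=w_x$ exists and is Lipschitz.} Constants in this step may depend on $x$ and $\hat g$. Take a collar $\{\rho\le\rho_0\}$ not containing $x$. On it $r+\log\rho$ is bounded, and it decreases as $\rho\searrow0$ along the coordinate lines. Consider the last segment in the collar of a minimizing geodesic from $x$ to $(\rho,p)$. Put $a=-\dot\rho/\rho$. The integral of $1-a$ over the segment is the increment of $r+\log\rho$, so it is bounded. The square of the tangential speed is $1-a^2\le2(1-a)$. Let $q$ be at distance $\epsilon$ from $p$. Move the segment by a diffeomorphism of $\partial X$ which sends $p$ to $q$ and is $C\epsilon$-close to the identity in $C^1$. The length increases by at most $C\epsilon\int(1-a^2)\le C\epsilon$, and reconnecting the initial point costs $C\epsilon$. So $r+\log\rho$ is uniformly Lipschitz in $p$, and it converges uniformly to $w$.

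\emph{Step 2: $\varphi=e^{-w/2}$ satisfies weakly}
\begin{equation}\label{yam}
-8\triangle_{\hat\gamma}\varphi+2K\varphi\le24\varphi^5 .
\end{equation}
Let $\phi$ be smooth, $\phi\le w$, with equality only at $p$. Let $\rho'$ be the defining function of $e^{-2\phi}\hat\gamma$, and $T=-\log\rho'$. In the collar of $\rho'$ we have $|\nabla T|=1$. The function $r-T$ decreases towards the boundary along the flow of $\nabla T$, and its boundary value is $w-\phi$. So $r\ge T$. Take minimizing geodesics from $x$ to points tending to $p$. Along their last segments in $\{\rho'\le\epsilon\}$, $r-T$ is nondecreasing, and its final values tend to $0$. Hence there is a point $z_\epsilon$ with $\rho'=\epsilon$ and $r=T$. As $\epsilon\to0$ these points tend to $p$, the only zero of $w-\phi$. The Laplacian comparison theorem gives
$$\hat\triangle T(z_\epsilon)\le3\coth(-\log\epsilon)=3+6\epsilon^2+O(\epsilon^4).$$
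By (\ref{FG2}), the scalar curvature of $e^{-2\phi}\hat\gamma$ at $p$ is at most $24$. This says that (\ref{yam}) holds in the viscosity sense. Since $\varphi$ is Lipschitz and the left side is linear, it holds weakly.

\emph{Step 3.} By Step 1, $\Vol\hat B(x,b)=(\frac13+o(1))e^{3b}\int\varphi^6$ as $b\to\infty$. So
$$\int_{\partial X}\varphi^6=\frac{\pi^2}{4}\Theta,$$
where $\Theta$ is the limit of the ratio of $\Vol\hat B(x,b)$ to the hyperbolic volume. By the Bishop--Gromov theorem it suffices to bound $\sup\varphi$ when $\Theta\le1-\eta$. Put $Y=24(\pi^2/4)^{2/3}$, the Yamabe constant of $S^3$. Aubin's inequality \cite{Au} states that
$$(Y-\epsilon)\|v\|_6^2\le8\|\nabla v\|_2^2+C(\epsilon)\|v\|_2^2 .$$
Multiplying (\ref{yam}) by $\varphi^{2q-1}$, $1<q\le3$, and using H\"older's inequality, we get
$$8\,\frac{2q-1}{q^2}\|\nabla\varphi^q\|_2^2\le Y\Theta^{2/3}\|\varphi^q\|_6^2+C .$$
For $q$ close to $1$ and $\epsilon$ small, depending on $\eta$, these inequalities bound $\|\varphi\|_{6q}$. Then $\varphi^4$ is bounded in $L^{3q/2}$, and Moser iteration for (\ref{yam}) bounds $\sup\varphi$.
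\end{pf}

\begin{prop}\label{bdry}
Every filling satisfies $|S|\le C$.
\end{prop}
\begin{pf}
By Lemma \ref{grad} i), $d_H\ge c\min\{u,1\}$. So (\ref{chen}) and (\ref{Sric}) give $|S|\le C(Z^{-3}+Z^{-1})$, and $|S|$ attains its maximum. Suppose the maxima $\lambda_j^3$ tend to infinity along a sequence of fillings. At the maximum points $Z\le C\lambda_j^{-1}$, and hence $d\le C\lambda_j^{-1}$ by Lemma \ref{grad} iv).

Rescale by $\lambda_j$, so that Lemma \ref{reg} applies. Since $\nabla S$ is bounded, we find points $x_j$ with $|S|\ge\frac12$ and $c\le d\le C$. On the shortest $\bar g$-geodesic from $\Sigma_\infty$ to $x_j$ we have $Z\ge cs$, and $Z=s+O(s^3)$ for small $s$. Its $g$-length from the parameter $s$ to $x_j$ is thus at most $C-\log s$. In the original scale this means $\min w_{x_j}\le C-\log\lambda_j$.

By Lemma \ref{volume}, the volume of $\hat B(x_j,1)$ tends to the hyperbolic value. Since $u(x_j)\to\infty$, these balls are far from $H$ and have bounded curvature by (\ref{chen}). A subsequence converges smoothly, and the limit is hyperbolic by the equality case of Bishop's theorem. So $|Ric+2g|(x_j)\to0$. But by (\ref{Sric}) this quantity equals $\frac12Z^3|S|\ge c$.
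\end{pf}

Lemma \ref{reg} now gives a collar $\{d\le c_0\}$ in which $\bar g$ and $Z$ are uniformly controlled with all derivatives. Since $\triangle u\ge0$, the maximum principle and the divergence theorem give
\begin{equation}\label{core}
u\le C\ \text{ outside the collar},\qquad \Area(H)\le C .
\end{equation}
Let $x$ lie outside the collar, with $u(x)\ge\epsilon$. By Lemma \ref{grad} iii), (\ref{core}) and volume comparison,
\begin{equation}\label{noncol}
\hat d(x,\{d=c_0\})\le C(\epsilon),\qquad \Vol\hat B(x,1)\ge C(\epsilon)^{-1}.
\end{equation}

\subsection{Estimates near the horizon}

When we multiply $\hat g$ by a constant $Q$, the function $u=|\partial_\tau|$ is multiplied by $\sqrt Q$. The surface gravity remains $1$, and $y$ is divided by $Q$.

\begin{lem}\label{blow}
Let $x_j$ be points in a sequence of fillings with $Q_j=|Rm|(x_j)\to\infty$. Suppose the metrics $Q_j\hat g_j$ satisfy $|Rm|\le4$ on balls about $x_j$ whose radii tend to infinity. Then, in these metrics, $d_H(x_j)$ is bounded, $K_H\ge-3/Q_j$, and $\liminf K_H(q_j)>0$ for all $q_j\in H$ at bounded distance from $x_j$.
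\end{lem}
\begin{pf}
The first two claims follow from (\ref{chen}) and Lemma \ref{grad} i). Suppose $K_H(q_j)\to0$ along a subsequence, and take a local limit at $q_j$. The group $O(2)$ acts linearly on the tangent balls, so the limit is a static Ricci flat metric with a horizon. On it, Lemma \ref{grad} i) and (\ref{B3}) become
$$y\le0,\qquad \triangle_6y=2|Ric|^2,$$
and $y=0$ at the center. By the strong maximum principle the limit is flat. Join $q_j$ to $x_j$ by a chain of boundedly many overlapping balls. By analyticity the local limits along the chain are all flat. This contradicts $|Rm|(x_j)=1$.
\end{pf}

Let $K_H^+$ denote the positive part of $K_H$.

\begin{lem}\label{eps}
There is $\epsilon_0>0$ with the following property. If $q\in H$, $0<b\le1$ and $\int_{H\cap\hat B(q,b)}K_H^+\le\epsilon_0$, then $|Rm|\le\epsilon_0^{-1}b^{-2}$ on $\hat B(q,b/2)$.
\end{lem}
\begin{pf}
Otherwise take a sequence of counterexamples with $\epsilon_0\to0$. Choose $x_j$ to maximize $|Rm|\,\hat d(\cdot,\partial\hat B(q,b))^2$ on $\hat B(q,b)$. The maxima tend to infinity, so Lemma \ref{blow} applies. We work in the rescaled metrics. Let $q_j\in H$ be nearest to $x_j$, and let $B_r$ be the intrinsic balls of $H$ about $q_j$. For each fixed $r$, $K_H$ and $\nabla K_H$ are bounded on $B_r$, and $\int_{B_r}K_H^+\to0$. Also $K_H\ge c$ on $B_c$, with $c$ independent of $j$. Hence $\Area(B_c)\to0$, and there is a simple geodesic loop at $q_j$ whose length tends to $0$.

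A disc bounded by this loop has total curvature at least $\pi$. So for fixed $R$ and large $j$, no $B_r$ with $1\le r\le R$ is a disc. As $\chi(H)\le0$, we get $\chi(B_r)\le0$ for almost all these $r$. The length $L(r)$ of $\partial B_r$ satisfies the Fiala--Hartman inequality \cite{Ha}
$$L(r_2)-L(r_1)\le\int_{r_1}^{r_2}\Big(2\pi\chi(B_r)-\int_{B_r}K_H\Big)dr$$
for almost all $r_1<r_2$. Put $A_j=\Area(B_1)$. By volume comparison, $L\le CA_j$ on $[1,2]$, and $\int_{B_r}K_H\ge(c'-o(1))A_j$ for $1\le r\le R$. Here $C$ and $c'>0$ do not depend on $R$. If $R$ is large, $L$ becomes negative, which is absurd.
\end{pf}

\begin{prop}\label{curv}
Every $q\in H$ satisfies $\hat d(q,\{d=c_0\})\le C$, and $|Rm(\hat g)|\le C$ on $X$.
\end{prop}
\begin{pf}
Since $K_H\ge-3$ and $\chi(H)\le0$, the Gauss--Bonnet formula and (\ref{core}) give
\begin{equation}\label{Kplus}
\int_HK_H^+\le3\Area(H)\le C .
\end{equation}
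Suppose $H\subset\hat B(q,b)$, $b\le1$. Test (\ref{lapf}) with a cutoff function which equals $1$ on $\hat B(q,2b)$ and vanishes outside $\hat B(q,3b)$. By Lemma \ref{grad} ii) and Bishop's theorem,
$$\Area(H)\le Cb^{-2}\Vol\hat B(q,3b)\le Cb^2 .$$
Fix $b_0\le1$ so small that $H\subset\hat B(q,b_0)$ implies $3\Area(H)\le\epsilon_0$. In that case Lemma \ref{eps} applies at $q$ with $b=1$. Otherwise, $H$ being connected, for every $n$ we find $n$ disjoint balls of radius $b_0/2n$ centered on $H\cap\hat B(q,b_0)$. By (\ref{Kplus}), for a fixed large $n$ Lemma \ref{eps} applies to one of them.

In either case the curvature is bounded on a ball of uniform size centered on $H\cap\hat B(q,1)$. Along the normal geodesic from its center, (\ref{static}) gives $u=r+O(r^3)$. So $u\ge c$ somewhere in $\hat B(q,2)$. The first claim now follows from (\ref{noncol}), and also $\Vol\hat B(q,1)\ge c$.

Suppose the curvature is not uniformly bounded, and let $x_j$ be maximum points of $|Rm|$. Lemma \ref{blow} applies. By the volume bound, the rescaled metrics subconverge smoothly to a complete non-flat Ricci flat manifold $X_\infty$ with Euclidean volume growth. The fields $\partial_\tau$ converge to a Killing field $\xi$ with $|\nabla|\xi||\le1$. Away from the zeros of $\xi$, the functions $\tau$ subconverge to an $\R/2\pi\mathbb Z$-valued function with $d\tau=|\xi|^{-2}\xi^\flat$. The horizons converge, near $x_j$, to a complete surface $H_\infty$ of zeros of $\xi$, along which $\nabla\xi$ is a planar rotation of unit speed. By Lemma \ref{blow}, $H_\infty$ has positive curvature. If it were compact, the Bonnet--Myers theorem would show that $H$ is a sphere. So it is unbounded.

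By \cite{CN} \cite{BKN}, the blow-downs of $X_\infty$ converge smoothly, away from the vertex, to $\R^4/\Gamma$, where $\Gamma$ is finite and acts freely on $S^3$. The limit of $\xi$ lifts to a linear Killing field on $\R^4$. Since $H_\infty$ is unbounded, this field vanishes at a point of $S^3$ and is a planar rotation of unit speed. So in suitable coordinates $(z_1,z_2)\in\mathbb C^2$ the limit of $|\xi|e^{i\tau}$ lifts to $z_1$. Thus $z_1$ is $\Gamma$-invariant, and $\Gamma$ is trivial. By the Bishop--Gromov theorem $X_\infty$ is flat, a contradiction.
\end{pf}

\subsection{A lower bound for $u$}

By Proposition \ref{curv}, $u=r+O(r^3)$ and $u'>0$ along short geodesics normal to $H$. As in Lemma \ref{reg}, the horizon has a normal collar $\{d_H\le c_1\}$ of uniform width. We take it disjoint from the other collar, and put $N_1=\{d_H\ge c_1\}\subset N$. It remains to exclude long regions of $N_1$ in which $u$ is very small.

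On $N_1$ we have $e\le C$, and $c\le Z\le C$ on $\{d_H=c_1\}$. We claim that
\begin{equation}\label{Zd}
cd\le Z\le Cd\quad\text{on }N_1 .
\end{equation}
For the upper bound, follow a shortest $\bar g$-path to $\Sigma_\infty$ until it leaves $N_1$, and use $|\bar\nabla Z|\le C$. For the lower bound, note that the radial retraction of $N$ onto $N_1$ is $C$-Lipschitz and does not decrease $u$. So by Lemma \ref{grad} iii), from any $x\in N_1$ we can raise $f$ by $1$ along a path in $N_1$ of $g$-length at most $C$. Its $\bar g$-length is at most $CZ(x)$, and we iterate.

\begin{lem}\label{censor}
Let $s>c_0$ and $U_s=\{d<s\}$. Then $\pi_1(\Sigma_\infty)\to\pi_1(U_s)$ is onto, and the $g$-area of $\{d=s\}$ is at most $C$.
\end{lem}
\begin{pf}
Consider the cover of $U_s$ defined by the image of $\pi_1(\Sigma_\infty)$. If the map is not onto, the boundary of this cover consists of a compact lift of $\Sigma_\infty$ and some other components. Every point is at $\bar g$-distance less than $s$ from the boundary. By connectedness, the distance from the compact lift to the other components is less than $2s$. Paths of length at most $2s-\epsilon$ between boundary points stay in $\{d\le s-\epsilon/2\}$. So this distance is realized by a geodesic $\sigma$ which meets the boundary only at its ends, and does so orthogonally.

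Along $\sigma$ we have $\bar Ric(\dot\sigma,\dot\sigma)=-2Z''/Z$ by (\ref{opt}). At the two ends $Z=0$, and $Z'$ equals $1$ and $-1$ respectively. The boundary is totally geodesic. So the sum of the second variations along $(Z+\epsilon)e_i$, with $e_1,e_2$ parallel, orthonormal and normal to $\sigma$, is
$$2\int\Big(Z'^2+\frac{Z''}{Z}(Z+\epsilon)^2\Big)=-8\epsilon+O(\epsilon^2).$$
This is negative for small $\epsilon>0$, contradicting minimality.

Now let $J$ be the $\bar g$-area element of the level sets of $d$ along a minimizing normal geodesic, and $\theta=(\log(J/Z^2))'$. The Riccati equation and (\ref{opt}) give $(Z^2\theta)'\le-\frac12Z^2\theta^2$, and $Z^2\theta$ vanishes initially. Hence the $g$-area element $J/Z^2$ is nonincreasing. By the area formula, $\{d=s\}$ has $g$-area at most that of $\{d=c_0\}$.
\end{pf}

\begin{prop}\label{depth}
$u\ge c$ on $N_1$.
\end{prop}
\begin{pf}
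Let $f$ attain its minimum $t_*$ over $N_1$ at $x$. Fix $L$ large and $\epsilon\in(0,1)$ small; they will be chosen depending only on $\mathcal K$. We assume that $t_*$ is very negative in terms of $L$ and $\epsilon$, and derive a contradiction.

\emph{Step 1: a sphere of bounded area enclosing $x$.} By Rifford's theorem \cite{Ri}, almost every $s$ is a regular value of the distance function $d$. For such $s$, the closure $\bar U_s$ is a compact manifold with Lipschitz boundary, homotopy equivalent to $U_s$. Choose such an $s$ with $|\log s+t_*+L|\le1$. By (\ref{Zd}), $d<s$ on $\{d_H=c_1\}$, $d(x)>s$, and
\begin{equation}\label{mid}
|f-t_*-L|\le C\quad\text{on }N_1\cap\{d=s\}.
\end{equation}
Let $\mathrm g$ be the genus of $\Sigma$. By Lemma \ref{censor}, $b_1(\bar U_s)\le2\mathrm g$. By Poincar\'e duality, the sum of the genera of the boundary components of $\bar U_s$ is at most $b_1(\bar U_s)$. One component is $\Sigma_\infty$. The components in the horizon collar are together homologous to $H$. So one of them maps to $\Sigma$ with nonzero degree, and has genus at least $\mathrm g$. Consequently all components of $N_1\cap\{d=s\}$ are spheres. They bound the compact region $N_1\cap\{d\ge s\}$, which contains $x$ in its interior. So one of them, $F_0$, is nonzero in $H_2(N\setminus\{x\})$. Its area is at most $C$ by Lemma \ref{censor}. We may smooth it, keeping this bound and (\ref{mid}).

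\emph{Step 2: a weighted minimal sphere.} Choose regular values $t_-\in(t_*,t_*+1)$ and $t_+\in(t_*+2L,t_*+2L+1)$ of $f$. Since $f\ge-C-Cd_H$ on $N_1$, the set $N_1\cap\{f\le t_+\}$ is far from $H$. By Lemma \ref{grad} ii), $e\le3+\epsilon$ on it. On $(t_-,t_+)$ define
$$\phi(t)=\sinh^{-2}\frac{t-t_-}{3}+\sinh^{-2}\frac{t_+-t}{3},\qquad \mu=-\frac{\phi'}{\phi}.$$
Then $|\mu|\le\frac23\sqrt{1+\phi}$, and therefore
\begin{equation}\label{mu}
\tfrac14\mu^2+\mu-1\le\phi .
\end{equation}
Also $\phi\ge ce^{-2L/3}$ everywhere, and $\phi(f)\le Ce^{-2L/3}$ on $F_0$.

Let $\Omega$ be the component of $N_1\cap\{t_-+\delta\le f\le t_+-\delta\}$ containing $F_0$. For small $\delta$ its boundary is strictly convex in the metric $\phi(f)g$, because $|\mu|\to\infty$ at the regular values $t_\pm$. As $x\notin\Omega$, $F_0$ is nontrivial in $\pi_2(\Omega)$. In a compact 3-manifold with strictly convex boundary and $\pi_2\ne0$, the least area of a homotopically nontrivial sphere is attained by a minimal sphere \cite{SU} \cite{MY}. Call it $F$. With areas measured in $g$, we get
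\begin{equation}\label{areas}
\int_F\phi\le\int_{F_0}\phi\le Ce^{-2L/3},\qquad \Area(F)\le C .
\end{equation}

\emph{Step 3: Gauss--Bonnet.} Let $\nu$, $A$ and $h=\mathrm{tr}A=\mathrm{div}_F\nu$ be the unit normal, second fundamental form and mean curvature of $F$ in $g$. Minimality for $\phi g$ means $h=\mu f_\nu$. From (\ref{static}) and $\triangle u=\triangle_Fu+hu_\nu+\nabla^2u(\nu,\nu)$ we get $Ric(\nu,\nu)=-u^{-1}\triangle_Fu-hf_\nu$. So the Gauss equation reads
$$K_F=-3+u^{-1}\triangle_Fu+hf_\nu+\det A .$$
We integrate, using $\det A\le h^2/4$ and $\int_Fu^{-1}\triangle_Fu=\int_F(e-f_\nu^2)$. Branch points could only increase $\int_FK_F$. By (\ref{mu}) and (\ref{areas}),
$$4\pi\le\int_F\Big(e-3+\big(\tfrac14\mu^2+\mu-1\big)f_\nu^2\Big)\le\int_F(\epsilon+4\phi)\le C\epsilon+Ce^{-2L/3}.$$
The constant $C$ does not depend on $L$ or $\epsilon$. So this is false for $L$ large and $\epsilon$ small.
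\end{pf}

\subsection{Proof of Theorem \ref{T1}}

\begin{pf}
The curvature bound is Proposition \ref{curv}. By Proposition \ref{depth} and (\ref{noncol}), the complement in $X$ of the collar $\{d<c_0\}$ has bounded diameter, and its unit balls have volume bounded below. Hence its injectivity radius is bounded below, and all derivatives of the curvature and of the Killing field $\partial_\tau$ are bounded there. The collar at infinity is controlled by Lemma \ref{reg}.

Apply the Cheeger--Gromov compactness theorem to $(N,g,u)$. We choose the comparison diffeomorphisms so that they respect the normal collars of $H$ and $\Sigma_\infty$ and are the identity on $\Sigma_\infty$. They then lift to equivalences of $\bar X$. In the limit, $u$ is positive off $H$ by Proposition \ref{depth}. So the limit is a filling.
\end{pf}

\section{Existence}

By the scaling of $u$ we may assume $\kappa=1$. By uniformization, $\gamma=e^{2\psi}\gamma_0$, where $\gamma_0$ has curvature $-1$ or $0$. Put $\gamma_s=e^{2s\psi}\gamma_0$ and $\hat\gamma_s=d\tau^2+\gamma_s$ for $s\in\R$. Let $\mathcal M_s$ be the set of equivalence classes of fillings of $\gamma_s$, and give $\mathcal M=\bigcup_s\mathcal M_s$ the quotient topology.

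An equivalence is an isometry of the compactified metrics $(1+u^2)^{-1}\hat g$. Suppose two sequences of such metrics converge in $C^2(\bar X)$ and are related by $C^1$ equivalences $\Psi_j$. The transformation law of the Christoffel symbols bounds $\Psi_j$ in $C^2$. So:

\medskip
\noindent$(\ast)$ \emph{A subsequence of $\Psi_j$ converges in $C^1(\bar X)$ to an equivalence of the limits. It is smooth if the limits are smooth, and it is the identity if they coincide.}
\medskip

\noindent In particular $\mathcal M$ is Hausdorff. By Theorem \ref{T1}, the projection $\mathcal M\to\R$ is proper.

\subsection{The local structure of $\mathcal M$}

Let $C^{j,\alpha}_\delta=\rho^\delta C^{j,\alpha}$ be the intrinsic weighted H\"older spaces of $O(2)$-invariant tensors. Let $\beta=-\mathrm{div}+\frac12d\,\mathrm{tr}$ be the Bianchi operator, and $\delta^*V=\frac12\mathcal L_V\hat g$. We use the following results of \cite{Lee} (see also \cite{GL} \cite{Bi}). They restrict to invariant tensors because the operators are self-adjoint and commute with $O(2)$.

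\medskip
(a) For $0<\delta<3$, the operator $\triangle_L+6:C^{2,\alpha}_\delta\to C^{0,\alpha}_\delta$ on symmetric 2-tensors is Fredholm of index zero, and its kernel is the $L^2$ kernel. The kernel is trivial if the sectional curvature is nonpositive.

(b) For $-1<\delta<4$, the operator $2\beta\delta^*=\nabla^*\nabla+3:C^{j+2,\alpha}_\delta\to C^{j,\alpha}_\delta$ is an isomorphism.
\medskip

\noindent We call a filling \emph{nondegenerate} if the kernel in (a) is trivial. This depends only on its class.

Fix a filling $\hat g_0$ of $\gamma_{s_0}$ in the form (\ref{FG}), with class $m_0$. For $s$ near $s_0$ and a cutoff function $\chi(\rho)$ equal to $1$ near $0$, put
$$\hat g^s=\hat g_0+\chi\rho^{-2}\big[(\hat\gamma_s-\rho^2P_{\hat\gamma_s})-(\hat\gamma_{s_0}-\rho^2P_{\hat\gamma_{s_0}})\big].$$
Then $|Ric(\hat g^s)+3\hat g^s|=O(\rho^3)$, and likewise for derivatives. Take $\delta=5/2$ and define
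$$\Phi(s,h)=Ric(\hat g)+3\hat g+\delta^*_{\hat g}\beta_{\hat g^s}(\hat g),\qquad \hat g=\hat g^s+h .$$
This is a real analytic map from a neighborhood of $(s_0,0)$ in $\R\times C^{2,\alpha}_\delta$ to $C^{0,\alpha}_\delta$, and $D_h\Phi(s_0,0)=\frac12(\triangle_L+6)$.

Let $(s,h)$ be a zero of $\Phi$ near $(s_0,0)$. By interior estimates $h\in C^{j,\alpha}_\delta$ for all $j$. Applying $\beta_{\hat g}$ to the equation and using (b), which is stable under small perturbations, we get $\beta_{\hat g^s}(\hat g)=0$. So $\hat g$ is Einstein. Since $\delta>2$, it has a $C^2$ compactification. Theorem A of \cite{CDLS} states that a $C^2$ conformally compact Einstein 4-metric with smooth conformal infinity takes the smooth form (\ref{FG}) after a $C^1$ change of collar which fixes the boundary. This collar is unique, hence equivariant. So $\hat g$ is $C^1$-equivalent to a filling, and it defines a class $\pi(s,h)\in\mathcal M_s$.

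\begin{lem}\label{local}
On the zeros of $\Phi$ near $(s_0,0)$, the map $\pi$ is injective, and it is continuous at $(s_0,0)$. The image of every neighborhood of $(s_0,0)$ is a neighborhood of $m_0$. The class $\pi(s,h)$ is nondegenerate if and only if $D_h\Phi(s,h)$ is invertible.
\end{lem}
\begin{pf}
Let $(s_j,h_j)\to(s_0,0)$ be zeros. The compactified metrics converge in $C^2(\bar X)$. By Theorem \ref{T1} the classes $\pi(s_j,h_j)$ subconverge, and by $(\ast)$ every limit is $m_0$. This proves continuity.

Suppose $(s_j,h_j')\to(s_0,0)$ are zeros with the same classes, related by equivalences $\Psi_j$. By $(\ast)$, $\Psi_j\to id$ in $C^1(\bar X)$. As $\Psi_j$ fixes the boundary, its displacement in the metric $\hat g_0$ tends to $0$ uniformly. The $\Psi_j$ are isometries between metrics tending to $\hat g_0$ with all derivatives. Hence $\Psi_j=\exp V_j$ with $V_j\to0$ in $C^{3,\alpha}_0$. Both $0$ and $V_j$ solve
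\begin{equation}\label{gauge}
\beta_{\hat g^{s_j}}\big((\exp V)^*\hat g_j\big)=0,
\end{equation}
where $\hat g_j=\hat g^{s_j}+h_j$. The linearizations in $V$ tend to $\nabla^*\nabla+3$, which is invertible for the weight $0$. So $V_j=0$ for large $j$. This proves injectivity.

Let $m_j\to m_0$, with representatives $\hat g_j\to\hat g_0$. The collars (\ref{FG}) converge smoothly, so we may assume that all $\hat g_j$ have this form in the same collar. Then $\hat g_j-\hat g^{s_j}\to0$ in $C^{l,\alpha}_3$ for every $l$. By (b) and the implicit function theorem, (\ref{gauge}) has solutions $V_j\to0$ in $C^{3,\alpha}_\delta$. So $m_j$ is represented by zeros of $\Phi$ tending to $(s_0,0)$.

Finally, let $\mathcal E$ be the linearization of $Ric+3\hat g$ at a zero $\hat g=\hat g^s+h$. Then
$$D_h\Phi=\mathcal E+\delta^*_{\hat g}\beta_{\hat g^s},\qquad \tfrac12(\triangle_L+6)=\mathcal E+\delta^*_{\hat g}\beta_{\hat g}.$$
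Both operators have index zero. Let $\beta'$ be either Bianchi operator. Since $\beta_{\hat g}\mathcal E=0$, (b) shows that the corresponding kernel is $\ker\mathcal E\cap\ker\beta'$. Since $\beta'\delta^*_{\hat g}$ is invertible, this space is isomorphic to $\ker\mathcal E/\mathrm{im}\,\delta^*_{\hat g}$. So the two kernels have the same dimension.
\end{pf}

\begin{lem}\label{parity}
There are a neighborhood $U$ of $m_0$ and an integer $n(m_0)$ with the following property. For all $s\ne s_0$ close to $s_0$, the number of nondegenerate classes in $U\cap\mathcal M_s$ is finite and congruent to $n(m_0)$ modulo $2$. These classes tend to $m_0$ as $s\to s_0$. If $m_0$ is nondegenerate, then $n(m_0)=1$.
\end{lem}
\begin{pf}
If $m_0$ is nondegenerate, use Lemma \ref{local} and the implicit function theorem. In general, the Lyapunov--Schmidt reduction identifies the zeros of $\Phi$ with those of a real analytic germ $F:(\R\times\R^l,(s_0,0))\to(\R^l,0)$. The nondegenerate zeros are those with $\det\partial_\xi F\ne0$.

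Complexify $F$. Let $\mathcal C$ be the union of the irreducible components of the germ $\{F=0\}$ which are not contained in $\{\det\partial_\xi F=0\}$. Where the determinant is nonzero, $\{F=0\}$ is a graph over $s$. So each component of $\mathcal C$ is a curve on which $s$ is not constant. In a small polydisc, the determinant vanishes on $\mathcal C$ at most at the center. Hence $\mathcal C$ is a covering of a punctured $s$-disc with a finite number $n(m_0)\ge0$ of sheets, all tending to the center. Its points there are exactly the nondegenerate complex zeros. For real $s$, the non-real ones occur in conjugate pairs. Now apply Lemma \ref{local}.
\end{pf}

\subsection{Proof of Theorem \ref{T2}}

\begin{pf}
Fix $s_0$. Cover the compact set $\mathcal M_{s_0}$ by the interiors of finitely many neighborhoods from Lemma \ref{parity}, centered at distinct points $m_1,\dots,m_l$. By properness they cover $\mathcal M_s$ for $s$ near $s_0$. The nondegenerate classes in the $i$-th neighborhood tend to $m_i$, so for $s$ close to $s_0$ none is counted twice. Thus the number of nondegenerate classes in $\mathcal M_s$ is finite on a punctured neighborhood of $s_0$, and it has a constant parity there. Call this parity $p(s_0)$. The function $p$ is locally constant on $\R$, hence constant. By properness, $p(s_0)=0$ if $\mathcal M_{s_0}$ is empty.

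By Lemma \ref{unique}, $\mathcal M_0$ consists of one Kottler metric. Its curvature operator is diagonal on decomposable 2-forms, with eigenvalues $-1+2m/r^3$ and $-1-m/r^3$. For $k=-1$ we have $m=0$, and for $k=0$ we have $0<2m\le r^3$. So its sectional curvature is nonpositive, and it is nondegenerate by (a). Therefore $p\equiv1$. In particular $\mathcal M_1$ is not empty, that is, $\gamma$ has a filling.
\end{pf}

\end{document}
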